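\documentclass{amsart}
\usepackage{amssymb,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\RS}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\VV}{\mathcal V}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Strong asymptotics without general position]{Gonchar, Nuttall, Pad\'e, Stahl, and Wronski: strong asymptotics without general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

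\begin{abstract}
We describe the strong asymptotics of the denominators and remainders of diagonal Pad\'e approximants for a class of functions that contains all irrational algebraic functions holomorphic at infinity and the products $\prod(z-a_j)^{\alpha_j}$. Nothing is assumed about the position of the branch points, the zeros of the jump on Stahl's compact, or the normality of the index. It follows that, for every algebraic function, the number of spurious poles and the size of the diagonal blocks of the Pad\'e table are bounded, as conjectured by Stahl and by Gonchar and the Chudnovskys, respectively. In particular, Roth's theorem for algebraic Laurent series in characteristic zero holds with $\varepsilon=0$. In place of local parametrices the proof uses a maximum principle for a non-holomorphic Wronskian.
\end{abstract}

\maketitle

\section{Pad\'e approximants and the position of the branch points}

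The diagonal Pad\'e approximants to a function $f$ with finitely many branch points converge in capacity outside a system of cuts $\Gamma$ of minimal logarithmic capacity. This was conjectured by Nuttall and proved by Stahl \cite{St85,St97}. Stahl's theorem leaves $o(n)$ poles of the $n$-th approximant unaccounted for, and these \emph{spurious} poles are what prevents uniform convergence. To see them one needs strong asymptotics, which according to another conjecture of Nuttall \cite{Nu84} should be governed by a scalar boundary value problem on $\Gamma$.

Two further conjectures depend on such information. Stahl \cite{St97b} conjectured that for an algebraic function the number of spurious poles stays bounded. Gonchar and the Chudnovskys conjectured that so does the size of the diagonal blocks of the Pad\'e table; see \cite{AY22} for the history. The latter statement says that the functional analogue of the Thue--Siegel--Roth theorem, due to Uchiyama \cite{Uc61}, remains true with $\varepsilon=0$. For solutions of Riccati equations, in particular for algebraic functions of degree two or three, it follows from a classical Wronskian argument, cf.~\cite{Ko59}.

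Strong asymptotics was found by Nuttall \cite{Nu86} for
\begin{equation}\label{jacobi}
f(z)=\prod_{j=1}^p(z-a_j)^{\alpha_j},\qquad \alpha_j\notin\Z,\quad \alpha_1+\dots+\alpha_p=0,
\end{equation}
with $p=3$, and by Stahl \cite{St96} and Suetin \cite{Su00} for hyperelliptic functions. Mart\'{\i}nez-Finkelshtein, Rakhmanov and Suetin \cite[Theorem 3.12]{MRS} treated \eqref{jacobi} for any $p$. They take the exponents real, $\Gamma$ connected and the index normal, and they assume that the apparent singularities of the Laguerre differential equation remain bounded and stay away from each other and from the vertices of $\Gamma$ \cite[Assumption 3.3]{MRS}. Aptekarev and Yattselev \cite{AY15} allowed general algebro-logarithmic branching of integrable order, provided that the jump of $f$ does not vanish and that the branch points are in \emph{general position}: they are endpoints of $\Gamma$, and exactly three arcs meet at every other vertex. The two conjectures follow for such functions \cite{AY22}.

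Beyond general position the known results are special. Yattselev \cite{Ya15} handled all contours for a class of weights that needs no local analysis. Barhoumi and Yattselev studied a symmetric cross \cite{BY20} and a three-legged star with a branch point at its center \cite{BY23}. The local models there involve parabolic cylinder functions and the Painlev\'e XXXIV equation. They may fail to exist or to match, and in \cite{BY23} the removal of all assumptions on $\Gamma$ is named as the eventual goal.

In this paper we remove these assumptions for all algebraic functions and for the functions \eqref{jacobi} with arbitrary complex exponents. The main result, Theorem~\ref{thm:main}, is an asymptotic formula of the same shape as in \cite{MRS}, valid for every large index. It contains $d$ wandering points, where $d$ is the explicit integer \eqref{defd}. The conjectures of Stahl and of Gonchar and the Chudnovskys follow with the bound $d$ (Theorems~\ref{thm:spurious} and~\ref{thm:roth}). For \eqref{jacobi} we also obtain the Liouville--Green formula of \cite{MRS}, with its error $\OO(1/n)$, unconditionally (Theorem~\ref{thm:jacobi}). In degenerate configurations we bound the number of parameters in the formula but do not compute all of them; see Remark~\ref{rem:limits}.

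We construct no local models. Instead we build near each vertex a smooth substitute for a Riccati equation, and show that its Wronskian still obeys a maximum principle. The substitute is an explicit holomorphic motion. The use of holomorphic motions to freeze moving targets is known in value distribution theory from the work of Yamanoi \cite{Yam}, and the maximum principle comes from the similarity principle of Carleman, Bers and Vekua \cite{Ve}. The cut-off in \eqref{defpsi} is a $\dbar$ version of the usual opening of lenses, in the spirit of \cite{MM}.

\section{Formulation of the problem}\label{sec:setting}

Let $f$ be holomorphic at infinity, and let $\P_n$ be the space of polynomials of degree at most $n$. A \emph{Pad\'e pair of index $n$} is any pair $P_n,Q_n\in\P_n$, $Q_n\not\equiv0$, with
\[
R_n:=Q_nf-P_n=\OO(z^{-n-1}),\qquad z\to\infty .
\]
The approximant $\pi_n=P_n/Q_n$ does not depend on the pair. We require neither that $\deg Q_n=n$ nor that $P_n$ and $Q_n$ be coprime.

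Let $\Gamma\subset\C$ be a compact finite union of analytic arcs with connected complement $D=\overline\C\setminus\Gamma$. Let $g$ be the Green function of $D$ with pole at infinity, and put $T=2\partial_zg$. Denote by $k_v\ge1$ the number of arcs issuing from $v\in\Gamma$, so that $k_v=2$ with finitely many exceptions. We call $\Gamma$ an \emph{$S$-compact} if
\begin{equation}\label{Scompact}
T^2(z)=U^2(z)\prod_{v\in\Gamma}(z-v)^{k_v-2},
\end{equation}
where $U$ is the monic polynomial whose zeros are the critical points of $g$ in $D$. From Stahl's theory we need only the geometric part.

\begin{theorem}[Stahl; Perevoznikova and Rakhmanov]\label{thm:stahl}
Suppose that $f$ continues meromorphically along all paths that avoid a finite set $\mathcal A\subset\C$, and that the continuation is multivalued. Then there is an $S$-compact $\Gamma$ such that $f$ is single-valued and meromorphic in $D\setminus\mathcal A$, and the jump of $f$ does not vanish identically on any subarc of $\Gamma$.
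\end{theorem}

This $\Gamma$ is Stahl's compact of minimal capacity, without its isolated points. See \cite{St85}, \cite[Section 3]{AY15} and \cite[Section 1]{Ya15}, and also \cite{Kom} concerning the proof of existence.

By \eqref{Scompact}, near $v\in\Gamma$ there is a conformal coordinate $x$, $x(v)=0$, in which
\begin{equation}\label{localg}
g=|\Im x^{k/2}|,\qquad k=k_v .
\end{equation}
On the universal cover of a punctured disc $0<|x|\le 2r_0$ consider the sectors
\[
\Sigma_j=\{2\pi j/k<\arg x<2\pi(j+1)/k\},\qquad j\in\Z .
\]
We write $f_j$ for the analytic continuation of $f|_{\Sigma_j}$ to the whole cover. Thus $f_{j+k}(xe^{2\pi i})=f_j(x)$.

\begin{definition}\label{def:class}
A function $f$, holomorphic at infinity, belongs to the class $\mathfrak F$ if there are an $S$-compact $\Gamma$ and a finite set $E\subset\Gamma$ of \emph{vertices}, containing all points with $k_v\ne2$, with the following properties. The function $f$ is meromorphic in $D$ with finitely many poles. It continues holomorphically across $\Gamma\setminus E$ from both sides, and $f_+\ne f_-$ at each point of $\Gamma\setminus E$. At each $v\in E$ the continuations $f_j$ exist and one of the following conditions holds; each of them also defines an integer $m_v$.
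\begin{itemize}
\item[(R)] All $f_j$ are holomorphic at $x=0$, and any two of them are either identical or take different values there. Then $m_v:=0$.
\item[(A)] All $f_j$ are meromorphic functions of $x^{1/q}$ at $0$, for some integer $q\ge1$. Then $m_v$ is the least integer $m\ge1$ such that $x^mf_j\to0$ for all $j$.
\item[(L)] All $f_j$ solve one equation $y'=\beta y+\gamma$, where $\beta$ and $\gamma$ are meromorphic at $0$ and $\beta$ has at most a simple pole. Then $m_v\ge0$ is the larger of the orders of their poles.
\end{itemize}
If several conditions hold at a vertex, any one of them may be selected.
\end{definition}

If $k_v=1$ then $m_v\ge1$, since otherwise $f$ would have no jump near $v$. Put
\begin{equation}\label{defw}
w:=\frac TU\prod_{v\in E}(z-v)^{m_v},\qquad\text{so that}\qquad w^2=\prod_{v\in E}(z-v)^{k_v+2m_v-2}.
\end{equation}
The function $w$ is holomorphic and zero-free in $D\setminus\{\infty\}$, and $w_+=-w_-$. Let $\nu$ be the number of components of $\Gamma$. They are trees, so the polynomial $w^2$ has degree $2d+2$, where
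\begin{equation}\label{defd}
d:=\sum_{v\in E}m_v-\nu-1\ge0 .
\end{equation}

By Theorem~\ref{thm:stahl}, \emph{every irrational algebraic function holomorphic at infinity belongs to $\mathfrak F$}. Indeed, we include in $E$ the singularities of $f$ on $\Gamma$ and the zeros of its jump, and then (A) holds at every vertex. The functions \eqref{jacobi} with distinct $a_j$ and complex $\alpha_j$ also belong to $\mathfrak F$. For them (L) holds with $\beta=f'/f$ and $\gamma=0$, so that $m_v=1$ at the points $a_j$, $m_v=0$ elsewhere, and $d=p-\nu-1$.

Throughout, $f\in\mathfrak F$. The letters $C$, $b$, $c$ denote positive constants that may change from line to line and depend neither on $n$ nor on the Pad\'e pair. We fix a small $r_0$, so that in particular the \emph{vertex discs} $|x|\le2r_0$ are disjoint and contain no poles of $f$ lying in $D$. In case (L) all differences $f_i-f_j$ are constant multiples of a single function $x^\alpha u(x)$ with $u$ holomorphic and $u(0)\ne0$, and the $f_j$ are obtained from it by variation of constants. Hence in all three cases, for fixed $i,j$ and bounded $\arg x$,
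\begin{equation}\label{power}
|f_j|\le C|x|^{-b},\qquad\text{and}\qquad |f_i-f_j|\ge C^{-1}|x|^{b}\quad\text{unless } f_i\equiv f_j .
\end{equation}
Moreover, $f_j\not\equiv f_{j-1}$.

Section~\ref{sec:wronski} contains the local maximum principle and Section~\ref{sec:surface} the function theory on the Riemann surface. They are combined in Section~\ref{sec:size} to bound $Q_n$ on $\Gamma$. The asymptotic formula is derived from that bound in Section~\ref{sec:asymptotics} and applied in Section~\ref{sec:consequences}.

\section{Riccati and Wronski, or a maximum principle at a vertex}\label{sec:wronski}

If all the $f_j$ solve a Riccati equation $y'=\VV(x,y)$, then $Q^2\bigl(\VV(x,P/Q)-(P/Q)'\bigr)$ is meromorphic, with a pole of bounded order, for any holomorphic $P$ and $Q$. Four or more branches do not in general solve such an equation. We therefore give up the holomorphy of $\VV$ and keep only that of its solutions. A dot stands for $d/dt$.

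\begin{lemma}\label{lem:field}
Let $y_1,\dots,y_m$ be distinct holomorphic germs vanishing at $t=0$, and let $\eta>0$. For some $t_0>0$ there is a smooth function $\VV(t,y)$ on $\{0<|t|\le t_0\}\times\C$ such that
\begin{enumerate}
\item[(a)] $\VV=0$ for $|y|\ge\eta$;
\item[(b)] each $y_j$ solves $\dot y=\VV(t,y)$, and the graph of a local holomorphic solution passes through every point;
\item[(c)] $|\VV_y|\le C/|t|$ and $|\VV_{\bar y}|\le C/(|t|\log|1/t|)$.
\end{enumerate}
If $m=1$, then $\VV$ can be taken smooth across $t=0$.
\end{lemma}

\begin{proof}
Let $m=1$. Take a smooth function $\chi$ supported in $|\xi|\le\eta/2$ with $\chi(0)=1$. For small $t$ the map $\xi\mapsto\xi+\chi(\xi)y_1(t)$ is a diffeomorphism of $\C$, equal to the identity for $|\xi|\ge\eta/2$. The formula
\[
\VV\bigl(t,\xi+\chi(\xi)y_1(t)\bigr):=\chi(\xi)\dot y_1(t)
\]
defines a function with all the required properties.

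In general we use induction on the largest order of vanishing of the differences $y_i-y_j$, $i\ne j$, which we take to be $0$ if $m=1$. Write $y_j/t=\xi_j+\widetilde y_j$ with $\xi_j\in\C$ and $\widetilde y_j(0)=0$. For each value $a$ taken by the $\xi_j$, the induction hypothesis applies to the family $\{\widetilde y_j:\xi_j=a\}$ and gives a function $\VV_a$. We use it with $\eta$ so small that the terms of
\[
\widetilde\VV(t,\xi):=\sum_a\VV_a(t,\xi-a)
\]
have disjoint supports. Then $\widetilde\VV$ satisfies (b) and (c) for the germs $y_j/t$, and it vanishes for $|\xi|\ge B$, with some $B>\max|\xi_j|$.

Put $t_1=\eta/(4B)$. Let $\chi:\R\to[0,1]$ now be smooth and non-increasing, with $\chi(u)=1$ for $u\le\log(\eta/2)$ and $\chi(u)=0$ for $u\ge\log\eta$. For $0<|t|<t_1$ and $y\ne0$ the equation
\begin{equation}\label{neck}
\log|y|=u+\chi(u)\log|t/t_1|
\end{equation}
has a unique solution $u(t,y)$, which is smooth, because the $u$-derivative of the right side is $1+|\chi'(u)|\log|t_1/t|\ge1$. The function $\Lambda(t,y):=\chi(u(t,y))$ equals $1$ for $|y|\le2B|t|$ and $0$ for $|y|\ge\eta$, and
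\begin{equation}\label{neckbound}
\left|\frac{\partial\Lambda}{\partial\log|y|}\right|=\frac{|\chi'|}{1+|\chi'|\log|t_1/t|}\le\frac1{\log|t_1/t|}.
\end{equation}
For small $t$ we set
\[
\VV(t,y):=\Lambda(t,y)\,\frac yt+t\,\widetilde\VV\Bigl(t,\frac yt\Bigr).
\]
Property (a) is clear, and (c) follows from \eqref{neckbound} and from (c) for $\widetilde\VV$. In the region $|y|<2B|t|$, which contains the graphs of the $y_j$, the function $t\xi(t)$ is a solution whenever $\dot\xi=\widetilde\VV(t,\xi)$. In the region $|y|>B|t|$ the second term vanishes. There $y=y_*(t/t_*)^{\Lambda(t_*,y_*)}$ is a solution through $(t_*,y_*)$, since by \eqref{neck} $u$ is constant along it. This proves (b).
\end{proof}

Applying $\partial/\partial\bar t$ to $\dot y=\VV(t,y)$ along holomorphic solutions, we get from (b)
\begin{equation}\label{integrable}
\VV_{\bar t}+\VV_{\bar y}\,\overline{\VV}=0 .
\end{equation}
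We also need the following form of the similarity principle.

\begin{lemma}\label{lem:similarity}
Let $t_0\le1/3$, and let $Y$ be smooth and bounded in $0<|t|\le t_0$, with $|\dbar Y|\le C_0|Y|/(|t|\log|1/t|)$. Then
\[
|Y(t)|\le C(\log|1/t|)^C\max_{|t|=t_0}|Y|,
\]
where $C$ depends only on $C_0$ and $t_0$. If $|\dbar Y|\le C_0|Y|$, the logarithmic factor can be omitted.
\end{lemma}

\begin{proof}
Put $a=\dbar Y/Y$ where $Y\ne0$ and $a=0$ elsewhere, and let
\[
u(t)=\frac1\pi\iint_{|s|<t_0}\frac{a(s)}{t-s}\,dA(s).
\]
The region $|s|\le2|t|$ contributes $\OO(1)$, and the rest at most $C\int_{|t|}^{t_0}dr/(r\log(1/r))$. So $|u|\le C+C\log\log|1/t|$, and $|u|\le C$ if $|a|\le C_0$. In the punctured disc $u$ is continuous, belongs locally to $W^{1,2}$, and satisfies $\dbar u=a$. By Weyl's lemma $Ye^{-u}$ is holomorphic there. It grows at most like a power of $\log|1/t|$, so the singularity at $0$ is removable. The maximum principle for $Ye^{-u}$ gives the assertion.
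\end{proof}

\begin{proposition}\label{prop:wronskian}
For each vertex $v$ there are $C,\delta_0>0$ with the following property. Let $P$ and $Q\not\equiv0$ be holomorphic in the vertex disc, and put $\Delta_j:=Qf_j-P$. Then there is a function $W$ on the universal cover of $0<|x|\le r_0$ such that, with $'=d/dx$,
\begin{align}
\bigl|W-(Q\Delta_j'-Q'\Delta_j)\bigr|&\le C\,|Q\Delta_j|/|x|\qquad\text{for all } j,\label{W1}\\
|W(x)|&\le C\,|x|^{-m_v-1+\delta_0}\sup_{|x|=r_0}|W| .\label{W2}
\end{align}
\end{proposition}

\begin{proof}
In case (L) take $W=\beta PQ+\gamma Q^2-P'Q+PQ'$. Then $Q\Delta_j'-Q'\Delta_j=W+\beta Q\Delta_j$, and $x^{m_v}W$ is holomorphic. Both claims follow, with $\delta_0=1$.

In case (A) put $x=t^q$. Only finitely many of the $f_j$ are distinct. Let $\mu\ge0$ be the largest order of their poles in $t$, so that $\mu/q<m_v$. Apply Lemma~\ref{lem:field} to the germs $y_j=t^{\mu+1}f_j$; as $r_0$ is small, we may take $t_0=r_0^{1/q}$. Define
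\[
y=t^{\mu+1}P/Q,\qquad Y=Q^2\bigl(\VV(t,y)-\dot y\bigr).
\]
Near a pole of $y$ we have $Y=-Q^2\dot y$ by (a), and this is holomorphic. So $Y$ is smooth for $t\ne0$. Away from the poles of $y$, \eqref{integrable} gives
\[
\dbar Y=Q^2\bigl(\VV_{\bar t}+\VV_{\bar y}\,\overline{\dot y}\bigr)=Q^2\,\VV_{\bar y}\,\overline{(\dot y-\VV)},\qquad\text{so that}\qquad|\dbar Y|=|\VV_{\bar y}|\,|Y| .
\]
Next, $y_j-y=t^{\mu+1}\Delta_j/Q$ and
\[
\VV(t,y)-\dot y=(\dot y_j-\dot y)+\VV(t,y)-\VV(t,y_j).
\]
By (c), $\VV$ is Lipschitz in $y$ with constant $C/|t|$. Therefore
\begin{equation}\label{Yest}
\bigl|t^{-\mu-1}Y-(Q\dot\Delta_j-\dot Q\Delta_j)\bigr|\le C|Q\Delta_j|/|t| .
\end{equation}
In particular $Y$ is bounded near $t=0$, and Lemma~\ref{lem:similarity} applies with constants independent of $P$ and $Q$. Put $W=t^{-\mu-1}Y\,dt/dx=t^{-\mu}Y/(qx)$. Then \eqref{Yest} is \eqref{W1}, and \eqref{W2} holds with any $\delta_0<m_v-\mu/q$.

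In case (R) put $t=x$ and $y=P/Q$. Apply the case $m=1$ of Lemma~\ref{lem:field} to $f_j-f_j(0)$ for each of the distinct germs $f_j$, translate the resulting functions by $f_j(0)$ in the variable $y$, and add them. For small $\eta$ the supports are disjoint, so the sum $\VV$ satisfies (b) for the germs $f_j$ and has bounded derivatives. The computation above, applied to $W=Q^2(\VV(t,y)-\dot y)$, gives \eqref{W1} and $|\dbar W|\le C|W|$. This $W$ is bounded, and Lemma~\ref{lem:similarity} yields \eqref{W2} with $\delta_0=1$.
\end{proof}

\section{The Riemann surface and Nuttall's boundary value problem}\label{sec:surface}

Let $\RS$ be the compact Riemann surface of $w$. It is connected and consists of two copies of $D$ glued crosswise along $\Gamma\setminus E$. We write $\bm z^{(1)},\bm z^{(2)}$ for the points over $z\in D$, identify $D$ with the first sheet, and denote the interchange of sheets by $\bm z\mapsto\bm z^*$. Over a vertex with $k_v$ odd lies one point, with local parameter $\tau=x^{1/2}$. Over a vertex with $k_v$ even lie two points, with $\tau=x$. Let $\bm E$ denote both the set of all these points and their sum as a divisor. The genus of $\RS$ is at most $d$, with equality exactly when the zeros of $w^2$ are simple.

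For $\bm a\in\RS$ let $\theta(\bm a,\cdot)$ be the abelian integral of the third kind with residues $+1$ at $\bm a$ and $-1$ at $\bm a^*$, with purely imaginary periods, and with real part odd under $*$. It is defined up to an imaginary constant, and we take it to be $0$ if $\bm a=\bm a^*$. The function $\Re\theta(\bm a,\bm z)$ is smooth in both variables for $\bm z\ne\bm a,\bm a^*$, being a difference of two values of the Green kernel of a $*$-invariant metric. We extend $\theta$ additively to divisors. The complex Green function is $G:=\theta(\infty^{(2)},\cdot)$; its real part is $g$ on the first sheet and $-g$ on the second. For a meromorphic function $\Theta\not\equiv0$ on $\RS$,
\begin{equation}\label{ratio}
\log\bigl|\Theta(\bm z)/\Theta(\bm z^*)\bigr|=\Re\theta(\dv\Theta,\bm z),
\end{equation}
because the difference of the two sides is harmonic on $\RS$ and odd.

Nuttall's problem concerns functions $\Psi$ whose values $\Psi^{(1)},\Psi^{(2)}$ on the two sheets satisfy
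\begin{equation}\label{bvp}
\Psi^{(2)}_\mp=(f_\mp-f_\pm)\,\Psi^{(1)}_\pm\qquad\text{on }\Gamma\setminus E .
\end{equation}
The jump of $f$ is holomorphic and zero-free near $\Gamma\setminus E$. So \eqref{bvp} is the gluing rule of a holomorphic line bundle $\LL$ over $\RS\setminus\bm E$, whose sections are the solutions of \eqref{bvp}.

\begin{lemma}\label{lem:frame}
In a punctured neighborhood of each $\bm v\in\bm E$ there is a holomorphic section $\sigma_{\bm v}$ of $\LL$ with $C^{-1}|x|^b\le|\sigma_{\bm v}|\le C|x|^{-b}$.
\end{lemma}

\begin{proof}
In the variable $\zeta=\log x$ the neighborhood is a left half-plane modulo $\zeta\mapsto\zeta+i\omega$, where $\omega=2\pi$ for even $k$ and $\omega=4\pi$ for odd $k$. A period contains an even number of sectors, and they lie on alternate sheets. Prescribe the section in $\Sigma_0$ as $e^{u}$, with $u$ holomorphic in the half-plane. By \eqref{bvp}, passing from $\Sigma_{j-1}$ to $\Sigma_j$ multiplies it by $\pm(f_j-f_{j-1})^{\pm1}$, with alternating exponents. The section closes up after one period if
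\[
u(\zeta+i\omega)-u(\zeta)=\log J(\zeta),
\]
where $J$ is, up to sign, a quotient of two products of equally many such differences. In case (L), $J$ is constant. In the other two cases (with $q=1$ for (R)),
\[
\log J=a\zeta+\sum_{l\ge0}b_le^{l\zeta/q},\qquad a\in\R ,
\]
and a constant is also of this form. A solution is
\[
u=a\Bigl(\frac{\zeta^2}{2i\omega}-\frac\zeta2\Bigr)+\sum_{l\ge0}b_l\,\epsilon_l(\zeta)\,e^{l\zeta/q},
\]
where $\epsilon_l=\zeta/(i\omega)$ if $e^{il\omega/q}=1$, and $\epsilon_l=(e^{il\omega/q}-1)^{-1}$ otherwise. Since $a$ is real, $\Re u=\OO(|\Re\zeta|)$ for bounded $\Im\zeta$. It remains to use \eqref{power}.
\end{proof}

We extend $\LL$ to $\RS$ by declaring the $\sigma_{\bm v}$ to be local frames.

\begin{lemma}\label{lem:product}
If $\Psi\not\equiv0$ is a meromorphic section of $\LL$, then $w\Psi^{(1)}\Psi^{(2)}$ is a rational function. Its order at $z\in\C$ is the sum of the orders of $\Psi$ at the points over $z$, plus, if $z\in E$, an integer independent of $\Psi$.
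\end{lemma}

\begin{proof}
By \eqref{bvp} the product $\Psi^{(1)}\Psi^{(2)}$ changes sign across $\Gamma\setminus E$, and so does $w$. Near a vertex, the same expression formed from the frames is single-valued, zero-free and of power growth, hence meromorphic. Writing $\Psi$ in these frames gives the assertion.
\end{proof}

Let $\Pi$ be the monic polynomial whose zeros are the poles of $f$ in $D$, and put
\[
\mathcal P:=\sum_{\Pi(z)=0}\bigl(\bm z^{(2)}-\bm z^{(1)}\bigr),
\]
counting multiplicities in both. Like every line bundle on $\RS$, $\LL$ has a meromorphic section $\sigma\not\equiv0$. We fix one and define the \emph{Szeg\H{o} function} $\mathcal S$ by
\begin{equation}\label{szego}
\mathcal S^2(z):=\frac{\sigma^{(1)}(z)}{\sigma^{(2)}(z)}\,\exp\bigl(-\theta(\dv\sigma+\mathcal P,z)\bigr),\qquad z\in D .
\end{equation}
Away from the poles of $f$ it is locally holomorphic and zero-free. Its modulus is single-valued, and $|\mathcal S_+\mathcal S_-(f_+-f_-)|=1$ on $\Gamma\setminus E$.

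Finally, we attach a smooth section of $\LL$ to a Pad\'e pair. At points of $D$ close to $\Gamma\setminus E$, let $f^*$ be the continuation of $f$ from the opposite side of the arc. Close to the poles of $f$, let $f^*=0$. Fix a smooth function $\kappa:D\to[0,1]$ that equals $1$ near $\Gamma\setminus E$ and near the poles, and is supported where $f^*$ is defined and different from $f$. For $|x|\le r_0$ we take $\kappa$ to depend only on $\arg x$, to equal $1$ in the first and last sixths of each sector, and to vanish in its middle third. Put
\begin{equation}\label{defpsi}
\psi^{(1)}:=Q_n+\frac{\kappa R_n}{f^*-f},\qquad\psi^{(2)}:=R_n .
\end{equation}
Where $\kappa=1$ we have $(f^*-f)\psi^{(1)}=Q_nf^*-P_n$. Hence $\psi$ satisfies \eqref{bvp}, and $\psi^{(1)}=P_n/f$ near the poles of $f$. The section $\psi$ is meromorphic on the second sheet, while on the first
\begin{equation}\label{dbarpsi}
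\dbar\psi^{(1)}=\frac{R_n\,\dbar\kappa}{f^*-f}.
\end{equation}

\section{Cartan and Poisson, or the size of the denominators on $\Gamma$}\label{sec:size}

In this section $n$ is large and we omit it from $P_n,Q_n,R_n$. Let $D_0$ be obtained from $D$ by removing the discs $|x|<r_0/2$ about the vertices, as well as small discs about the poles of $f$ on which $\kappa=1$. From now on Pad\'e pairs are normalized by
\begin{equation}\label{normalization}
\sup_{D_0}X=1,\qquad X:=|Q|e^{-ng}+|R|e^{ng}.
\end{equation}
Our aim is to show that $M:=\max_\Gamma|Q|$ grows at most like a power of $n$.

\begin{lemma}\label{lem:elementary}
At each vertex, for $n^{-3}\le|x|\le r_0$,
\begin{equation}\label{crude}
|Q|\le Me^{ng},\qquad|R|\le n^cMe^{-ng},\qquad|P|\le n^cMe^{ng},
\end{equation}
and the first inequality holds in the whole plane. If $M>2$, then at some vertex there is a point $x_1\in\Gamma$ with $n^{-3}\le|x_1|\le r_0/2$ and $|Q(x_1)|\ge M/2$.
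\end{lemma}

\begin{proof}
The first inequality is that of Bernstein and Walsh. By \eqref{localg}, $g\le C\operatorname{dist}(\cdot,\Gamma)^{1/2}$ near $\Gamma$, so Cauchy's estimate on discs of radius $n^{-2}$ gives $|Q'|\le Cn^2M$ on $\Gamma$. By \eqref{normalization}, $|Q|\le1$ on $\Gamma$ outside the discs $|x|<r_0/2$. These two facts provide $x_1$.

Fix a polynomial $B$, equal to $\Pi$ times a high power of $\prod_{v\in E}(z-v)$. For $n\ge\deg B$, the function $BR$ is the Cauchy integral over $\Gamma$ of $B(f_+-f_-)Q$. This density vanishes at the vertices and has Lipschitz norm at most $Cn^2M$ on each arc. Hence $|BR|\le Cn^2M$ in $D$. The function $\log|BR|+(n+1-\deg B)g$ is subharmonic in $D$, infinity included, so $|BR|e^{ng}\le Cn^2M$ on bounded sets. This gives the bound for $R$. The bound for $P=Qf-R$ follows from \eqref{power}.
\end{proof}

Call a vertex \emph{exceptional} if $k$ is even and $f_i\equiv f_{i+2}\equiv\dots\equiv f_{i+k}$ for some $i$. At such a vertex the problem is triangular and the Wronskian is not needed.

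\begin{lemma}\label{lem:exceptional}
At an exceptional vertex, $|Q|\le C|x|^{-b}$ on $\Gamma\cap\{|x|\le r_0\}$.
\end{lemma}

\begin{proof}
The function $\varphi=f_i$ is single-valued, hence meromorphic at $0$ by \eqref{power}. Call a sector $\Sigma_j$ even or odd according to the parity of $j-i$. Let $\widehat G=\pm\sqrt{-1}\,x^{k/2}$ be the holomorphic function whose real part is $g$ in the even sectors and $-g$ in the odd ones. The meromorphic function $\Delta=Q\varphi-P$ equals $R$ in the even sectors and $R+(\varphi-f)Q$ in the odd ones. So $|\Delta e^{n\widehat G}|\le C$ on $|x|=r_0$ by \eqref{normalization}, and by the maximum principle
\begin{equation}\label{Deltabound}
|\Delta e^{n\widehat G}|\le C|x|^{-b},\qquad|x|\le r_0 .
\end{equation}
For each odd sector take a smooth function $\kappa_j(\arg x)$ that equals $1$ on $\Sigma_j$ and is supported in $\Sigma_j$ enlarged by a third of a sector on either side. Summing over the $k/2$ odd sectors of the disc, put
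\[
Z=e^{-n\widehat G}\Bigl(Q+\sum_j\frac{\kappa_j\Delta}{f_j-\varphi}\Bigr).
\]
In an odd sector $Z=e^{-n\widehat G}R/(f-\varphi)$. Thus $|Z|\le C$ on the whole circle $|x|=r_0$. The function $\dbar Z$ is supported in the even sectors, where $|e^{-2n\widehat G}|\le1$, so $|\dbar Z|\le C|x|^{-b}$ by \eqref{Deltabound} and \eqref{power}.

For a function $\phi$ on a subdisc or subannulus of the unit disc, subtracting the area Cauchy transform of $\dbar\phi$ shows that
\begin{equation}\label{pompeiu}
\phi=\text{holomorphic}+\OO(\sup|\dbar\phi|),\qquad\sup|\phi|\le\sup_{\text{boundary}}|\phi|+C\sup|\dbar\phi| .
\end{equation}
Applied to $x^lZ$ with a large fixed integer $l$, this gives $|Z|\le C|x|^{-l}$. On $\Gamma$ we have $|e^{n\widehat G}|=1$, and the assertion follows from \eqref{Deltabound} and the definition of $Z$.
\end{proof}

For $\lambda\ge1$ put
\[
r(\lambda):=\Bigl(\frac{\lambda\log n}{n}\Bigr)^{2/k}\ge n^{-2},\qquad\text{so that}\quad e^{ng}\le n^\lambda\ \text{ for }|x|\le r(\lambda).
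\]
Near $\bm v\in\bm E$ consider the smooth scalar function $\phi:=\psi e^{-nG}/\sigma_{\bm v}$. On the support of $\dbar\kappa$ we have $g\ge\frac12|x|^{k/2}$. So \eqref{dbarpsi}, \eqref{crude} and Lemma~\ref{lem:frame} give
\begin{equation}\label{phibounds}
|\phi|\le n^cM,\qquad|\dbar\phi|\le n^cM\exp\bigl(-n|x|^{k/2}\bigr),\qquad n^{-3}\le|x|\le r_0 .
\end{equation}
In the same range, $X(x)$ and the larger of the values of $|\phi|$ at the two points over $x$ agree up to a factor $n^c$.

\begin{lemma}\label{lem:locate}
There are constants $\lambda_0$ and $c_0$ such that, if $M\ge n^{c_0}$, then at some non-exceptional vertex there is a point $x_0$ with
\[
|x_0|\le r(\lambda_0),\qquad\max\bigl(|P(x_0)|,|Q(x_0)|\bigr)\ge n^{-c_0}M .
\]
\end{lemma}

\begin{proof}
Take $x_1$ from Lemma~\ref{lem:elementary}. For large $c_0$ its vertex is non-exceptional, by Lemma~\ref{lem:exceptional}. If $|x_1|\le r(\lambda_0)$, take $x_0=x_1$. Otherwise apply \eqref{pompeiu} to $\phi$ on the one or two annuli of $\RS$ over $r(\lambda_0)\le|x|\le r_0$. By \eqref{normalization} and \eqref{phibounds},
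\[
M\le n^{c}\Bigl(1+\sup_{|x|=r(\lambda_0)}X+n^{-\lambda_0}M\Bigr),
\]
with $c$ independent of $\lambda_0$. Choose $\lambda_0=c+1$. If $c_0\ge c+1$, then $X\ge n^{-c}M/2$ somewhere on the circle $|x|=r(\lambda_0)$. On this circle $X$ is at most a fixed power of $n$ times $\max(|P|,|Q|)$, so it is enough to increase $c_0$.
\end{proof}

The next lemma is where the Wronskian enters.

\begin{lemma}\label{lem:circle}
At a non-exceptional vertex there is a constant $c_1$ with the following property. For every $\lambda\ge1$ there is $c(\lambda)$ such that, if $n$ is large and $M\ge n^{c(\lambda)}$, then for some $r\in[r(\lambda),2r(\lambda)]$ the inequality
\begin{equation}\label{decay}
\max(|P|,|Q|)\le n^{c_1}Me^{-ng}
\end{equation}
holds on more than half of the $k$ arcs into which $\Gamma$ divides the circle $|x|=r$.
\end{lemma}

\begin{proof}
Since $P=Qf-R$, by \eqref{crude} it suffices to prove such a bound for $Q$. If $|Q|\le n^{-\lambda}M$ on $|x|=r(\lambda)$, then it holds on that entire circle. So assume that $|Q(x')|>n^{-\lambda}M$ at a point with $|x'|=r(\lambda)$.

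We use Cartan's minimum modulus theorem \cite[Chapter I, Theorem 11]{Le}: if $F$ is holomorphic for $|x|\le6\varrho$, $F(0)=1$ and $0<\eta<1$, then $\log|F|\ge-C(\eta)\log\max|F|$ in $|x|\le\varrho$, outside discs whose radii add up to at most $4\eta\varrho$. Take $F=Q(x'+\cdot)/Q(x')$, $\varrho=3r(\lambda)$ and $\eta=1/25$. By \eqref{crude}, $\max|F|\le n^{C\lambda}$. The diameters of the excluded discs add up to less than $r(\lambda)$. Hence there is $r\in[r(\lambda),2r(\lambda)]$ with
\begin{equation}\label{minmod}
|Q|\ge n^{-C\lambda}M\qquad\text{on }|x|=r .
\end{equation}

Let $W$ be given by Proposition~\ref{prop:wronskian}. Let $x\in\overline{\Sigma_j}$ with $|x|=r_0$. By \eqref{normalization}, $|Q|\le Ce^{ng(x)}$ and $|\Delta_j|\le Ce^{-ng(x)}$ on the disc of radius $1/n$ about $x$. (If this disc leaves $\Sigma_j$, then $ng=\OO(1)$ on it, and $\Delta_j=R+(f_j-f)Q$.) Cauchy's estimate and \eqref{W1} give $|W|\le Cn$ for $|x|=r_0$. By \eqref{W2},
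\begin{equation}\label{Wbound}
|W|\le Cn\,|x|^{-m_v-1+\delta_0},\qquad0<|x|\le r_0 .
\end{equation}
Note that this derivation is valid at every vertex and for every value of $M$.

By \eqref{power} we can fix $a$, independent of $\lambda$, such that any two non-identical functions among $f_0,\dots,f_{2k}$ differ by at least $n^{1-a}$ for $n^{-2}\le|x|\le r_0$ and $0\le\arg x\le6\pi$. By \eqref{minmod} and \eqref{Wbound} we can choose $c(\lambda)$ so that $|W|/|Q|^2\le n^{-a}$ on $|x|=r$. Dividing \eqref{W1} by $|Q|^2$, we find that the functions $\varepsilon_j=f_j-P/Q=\Delta_j/Q$ satisfy
\begin{equation}\label{gronwall}
|\varepsilon_j'|\le C|\varepsilon_j|/r+n^{-a}\qquad\text{on }|x|=r .
\end{equation}

Call an index $j$ \emph{close} if $|\varepsilon_j|<n^{-a}$ at some point of the circle in $\Sigma_j$. This property has period $k$ in $j$. If $j\in[0,2k]$ is close, then \eqref{gronwall} and Gronwall's inequality give $|\varepsilon_j|\le Cn^{-a}$ on the whole arc $|x|=r$, $0\le\arg x\le6\pi$. By the choice of $a$, it follows that $f_i\equiv f_j$ for any two close indices in $[0,2k]$. In particular, two consecutive indices cannot both be close. If exactly half of the indices in a period were close, they would alternate, and the vertex would be exceptional. So more than half of them are not close. On the corresponding arcs $|Q|\le n^a|R|\le n^{a+c}Me^{-ng}$ by \eqref{crude}.
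\end{proof}

\begin{proposition}\label{prop:polynomial}
There is a constant $c$ such that $\max_\Gamma|Q_n|\le n^c$ for all large $n$ and all Pad\'e pairs normalized by \eqref{normalization}.
\end{proposition}

\begin{proof}
Fix a large $\lambda$ and suppose that $M\ge n^{\max(c_0,c(\lambda))}$. Take $x_0$ from Lemma~\ref{lem:locate}, and $r$ from Lemma~\ref{lem:circle} at the same vertex. The function $u=\log\max(|P|,|Q|)-\log M$ is subharmonic. By \eqref{crude} and \eqref{decay}, on $|x|=r$,
\[
u\le c\log n\pm nr^{k/2}\bigl|\sin(\tfrac k2\arg x)\bigr| ,
\]
where $c$ does not depend on $\lambda$ and the sign is minus on more than half of the $k$ arcs. The mean value of $\pm|\sin(\frac k2\arg x)|$ is therefore at most $-2/(\pi k)$. Since $|x_0|/r\le(\lambda_0/\lambda)^{2/k}$, for large $\lambda$ the Poisson kernel at $x_0$ differs from $1$ by at most $1/(\pi k)$. As $nr^{k/2}\ge\lambda\log n$, we get
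\[
-c_0\log n\le u(x_0)\le\Bigl(c-\frac\lambda{\pi k}\Bigr)\log n .
\]
This is false if $\lambda$ was chosen large enough.
\end{proof}

\section{Nuttall and Szeg\H{o}, or the strong asymptotics}\label{sec:asymptotics}

For a positive integer $N$ consider the line bundles
\[
\LL_n:=\LL\bigl(n\infty^{(1)}-(n+1)\infty^{(2)}+N\bm E+\mathcal P\bigr).
\]
The non-zero holomorphic sections of $\LL_n$ are the meromorphic solutions $\Psi$ of \eqref{bvp} for which the divisor
\begin{equation}\label{defD}
\mathcal D(\Psi):=\dv\Psi+n\infty^{(1)}-(n+1)\infty^{(2)}+N\bm E+\mathcal P
\end{equation}
is effective. The section $\psi$ of \eqref{defpsi} is a smooth section of $\LL_n$ over $\RS\setminus\bm E$.

Fix a conformal metric on $\RS$, and let $K_\RS$ be the canonical bundle. For large $N$ the bundle $\LL_0\otimes K_\RS^{-1}$ has positive degree, so $\LL_0$ has a smooth Hermitian metric $\|\cdot\|$ for which the curvature of $\LL_0\otimes K_\RS^{-1}$ is positive. We give $\LL_n$ the metric $\|\Psi\|_n:=\|\Psi e^{-nG}\|$. Locally, multiplication by $e^{-nG}$ is a holomorphic isometry of $\LL_n$ onto $\LL_0$, so the curvature does not depend on $n$. H\"ormander's theorem \cite[Chapter VIII, \S6]{De} then says that for each smooth $\LL_n$-valued $(0,1)$-form $\alpha$ there is a section $\xi$ with $\dbar\xi=\alpha$ whose $L^2$ norm is at most $C$ times that of $\alpha$, with $C$ independent of $n$. By \eqref{pompeiu} and the mean value inequality in finitely many coordinate discs,
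\begin{equation}\label{hormander}
\sup\|\xi\|_n\le C\sup\|\alpha\|_n .
\end{equation}

We can now show that Nuttall's problem describes the Pad\'e pair to any prescribed order.

\begin{proposition}\label{prop:nuttall}
For each $s>0$ there is $N$ such that, for all large $n$ and each normalized Pad\'e pair, $\LL_n$ has a holomorphic section $\Psi_n$ with
\[
C^{-1}\le\sup_\RS\|\Psi_n\|_n\le C,\qquad\|\psi-\Psi_n\|_n\le Cn^{-s},
\]
the second inequality holding outside the discs $|x|<n^{-1/(2k)}$ about the vertices. In particular, locally uniformly in $\C\setminus\Gamma$ away from the poles of $f$,
\begin{equation}\label{additive}
Q_n=\Psi_n^{(1)}+\OO(n^{-s}e^{ng}),\qquad R_n=\Psi_n^{(2)}+\OO(n^{-s}e^{-ng}).
\end{equation}
\end{proposition}

\begin{proof}
Near $\bm v\in\bm E$ consider the annulus over $n^{-1/k}\le|x|\le r_0$. In the parameter $\tau$ its inner radius is $\tau_n\le n^{-1/(2k)}$. By \eqref{phibounds} and Proposition~\ref{prop:polynomial}, on this annulus $|\phi|\le n^c$ and $|\dbar\phi|\le n^ce^{-\sqrt n}$. By \eqref{pompeiu}, $\phi$ differs by $\OO(n^ce^{-\sqrt n})$ from a Laurent series $\sum b_l\tau^l$, and $|b_{-l}|\le Cn^c\tau_n^l$ for $l>0$. Let $\phi_N=\sum_{l\ge-N}b_l\tau^l$. For $|\tau|\ge\tau_n^{1/2}$, that is, for $|x|\ge n^{-1/(2k)}$, the omitted terms add up to $\OO(n^c\tau_n^{N/2})$. Thus $\phi-\phi_N=\OO(n^{-s})$ there, if $N$ is large.

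Replace $\phi$ by $\phi_N$ for $|x|\le r_0/2$, and interpolate between them with a fixed cut-off function for $r_0/2\le|x|\le r_0$. This turns $\psi$ into a smooth section $\widehat\psi$ of $\LL_n$ over all of $\RS$. Outside the discs $|x|<r_0/2$, the support of $\dbar\kappa$ is a compact subset of $D$ contained in $D_0$, so $\|\dbar\psi\|_n$ is exponentially small there by \eqref{dbarpsi}. Consequently $\sup\|\dbar\widehat\psi\|_n=\OO(n^{-s})$.

By \eqref{normalization}, and by the maximum principle near $\bm E$, the poles and $\infty^{(2)}$, the quantity $\sup\|\widehat\psi\|_n$ is bounded. It is also bounded away from zero, because on $D_0$ we have $X\le C\|\psi(\bm z^{(1)})\|_n+C\|\psi(\bm z^{(2)})\|_n$. Take $\Psi_n=\widehat\psi-\xi$, where $\dbar\xi=\dbar\widehat\psi$ and \eqref{hormander} holds. Finally, $Q_n-\psi^{(1)}=\OO(e^{-ng})$ on the compact sets in question, which gives \eqref{additive}.
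\end{proof}

From now on $s=1$. The section $\Psi_n$ has a bounded number of zeros, and the Wronskian shows that all but $d$ of them are close to the vertices. By Lemma~\ref{lem:product},
\[
F_n:=w\,\Psi_n^{(1)}\Psi_n^{(2)}
\]
is rational and is $\OO(z^d)$ at infinity, and its finite poles lie in $E$ and have bounded orders. On compact subsets of $\C\setminus E$, uniformly in $n$,
\begin{equation}\label{Fnorm}
|F_n(z)|\asymp\|\Psi_n(\bm z^{(1)})\|_n\,\|\Psi_n(\bm z^{(2)})\|_n\le C .
\end{equation}
For a polynomial $h$ let $\|h\|$ be the largest modulus of its coefficients.

\begin{lemma}\label{lem:principal}
There is $\delta_1>0$ such that the coefficients of the principal parts of $F_n$ at the vertices are $\OO(n^{-\delta_1})$. The polynomial part $\widehat h_n\in\P_d$ of $F_n$ satisfies $C^{-1}\le\|\widehat h_n\|\le C$.
\end{lemma}

\begin{proof}
In the middle third of $\Sigma_0$ we have $\kappa=0$. By Proposition~\ref{prop:nuttall} and Lemma~\ref{lem:frame}, for $n^{-1/(2k)}\le|x|\le r_0$ the functions $u_1=Q_ne^{-nG}$ and $u_2=R_ne^{nG}$ are $\OO(|x|^{-b})$ there, and
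\[
F_n-wQ_nR_n=\OO(n^{-1}|x|^{-2b}).
\]
Fix $0<\epsilon<\min\{1/(2k),1/(2b+1)\}$, and let $I$ be the arc of the circle $|x|=r:=n^{-\epsilon}$ in the middle sixth of $\Sigma_0$. We have
\[
Q_nR_n'-Q_n'R_n=-2nG'Q_nR_n+u_1u_2'-u_1'u_2 .
\]
So \eqref{W1} and Cauchy's estimate give $W=-2nG'Q_nR_n+\OO(r^{-2b-1})$ on $I$. By \eqref{defw}, $|w|\asymp|x|^{m_v}|G'|$. We may assume $\delta_0\le1$, and \eqref{Wbound} yields
\[
|F_n|\le Cr^{-1+\delta_0}+Cn^{-1}r^{-2b-1}\le Cr^{-1+\delta_0}\qquad\text{on }I .
\]
The regular part of $F_n$ at $x=0$ is bounded, by \eqref{Fnorm} on $|x|=r_0$. So the principal part $\sum_{l\ge1}b_lx^{-l}$ obeys the same bound on $I$. It is a polynomial of bounded degree in $r/x$, and $r/x$ runs over a fixed arc of the unit circle. By the equivalence of norms, $|b_l|r^{-l}\le Cr^{-1+\delta_0}$, so $b_l=\OO(n^{-\epsilon\delta_0})$. The same then holds for the principal part in the variable $z$.

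The upper bound for $\widehat h_n$ follows from \eqref{Fnorm}. Suppose that $\widehat h_n\to0$ along a subsequence. Then $F_n\to0$ in $\C\setminus E$. In each coordinate disc the $\Psi_ne^{-nG}$ are uniformly bounded holomorphic sections of $\LL_0$. So along a further subsequence $\|\Psi_n\|_n$ converges uniformly to a function that is locally the norm of a holomorphic section. The limit is not identically zero and $\RS$ is connected, so it has finitely many zeros. This contradicts \eqref{Fnorm}.
\end{proof}

By Lemma~\ref{lem:product} there are integers $N_v$, independent of $n$ and positive if $N$ is large, such that $\widetilde F_n=F_n\prod_{v\in E}(z-v)^{N_v}$ belongs to $\P_{d'}$, $d'=d+\sum N_v$, and its $d'$ zeros on the sphere are the projections of the points of the divisor $\mathcal D(\Psi_n)$ in \eqref{defD}. Here a drop in degree counts as a zero at infinity. By Lemma~\ref{lem:principal},
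\[
\Bigl\|\widetilde F_n-\widehat h_n\prod_{v\in E}(z-v)^{N_v}\Bigr\|=\OO(n^{-\delta_1}).
\]
The zeros of polynomials in $\P_{d'}$ with norms comparable to $1$ are H\"older continuous functions of the coefficients, with exponent $1/d'$, in the spherical metric. So with $\delta=\min\{1,\delta_1/(2d')\}$ we can write
\[
\mathcal D(\Psi_n)=\bm z_{1,n}+\dots+\bm z_{d,n}+\mathcal D_n',
\]
where $\mathcal D_n'$ consists, for each $v\in E$, of $N_v$ points at distance $\OO(n^{-\delta})$ from the points over $v$. Moving each of them to the nearby point of $\bm E$, we obtain an effective divisor $\mathcal E_n$ of degree $N_v$ over each vertex $v$. There are finitely many such divisors, and only one if all $k_v$ are odd. Let $z_{j,n}$ be the projection of $\bm z_{j,n}$. Let $h_n\in\P_d$ be $\widetilde F_n$ divided by the monic polynomial that vanishes at the projection of $\mathcal D_n'$. Finally, put $\mathcal D_*:=\dv\sigma+N\bm E+\mathcal P$ and
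\begin{equation}\label{defH}
\mathcal H_n(z):=\Bigl(n+\frac12\Bigr)G(z)+\frac12\sum_{j=1}^d\theta(\bm z_{j,n},z)+\frac12\,\theta(\mathcal E_n,z).
\end{equation}
We have arrived at the main result.

\begin{theorem}\label{thm:main}
Let $f\in\mathfrak F$, and let $w$, $d$ and $\mathcal S$ be given by \eqref{defw}, \eqref{defd} and \eqref{szego}. There are $\delta,C>0$ and a finite set of divisors supported on $\bm E$ such that the following holds for every large $n$ and every Pad\'e pair of index $n$ normalized by \eqref{normalization}. There are points $\bm z_{1,n},\dots,\bm z_{d,n}\in\RS$, a divisor $\mathcal E_n$ from that set, and a polynomial $h_n\in\P_d$ with zeros $z_{j,n}$ and $C^{-1}\le\|h_n\|\le C$, with these properties.

\emph{(i)} Locally uniformly in $D$ away from the poles of $f$,
\[
wQ_nR_n=h_n+\OO\bigl(n^{-\delta}(1+|z|)^d\bigr).
\]

\emph{(ii)} Let $K\subset\C\setminus\Gamma$ be a closed disc without poles of $f$, and let $\varepsilon>0$. With a suitable choice of the imaginary constant in \eqref{defH},
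\[
Q_n=\Bigl(\frac{h_n}{w}\Bigr)^{1/2}\mathcal S\,e^{\mathcal H_n}\bigl(1+\OO(n^{-\delta})\bigr),\qquad
R_n=\Bigl(\frac{h_n}{w}\Bigr)^{1/2}\frac{e^{-\mathcal H_n}}{\mathcal S}\bigl(1+\OO(n^{-\delta})\bigr),
\]
uniformly for $z\in K$ at distance at least $\varepsilon$ from the points $z_{j,n}$.

\emph{(iii)} The Abel map sends the divisor
\[
\bm z_{1,n}+\dots+\bm z_{d,n}+\mathcal E_n-\mathcal D_*-n\infty^{(1)}+(n+1)\infty^{(2)}
\]
to a point at distance $\OO(n^{-\delta})$ from the origin of the Jacobian of $\RS$.
\end{theorem}

\begin{proof}
By construction $F_n=h_n(1+\OO(n^{-\delta}))$ on compact subsets of $D$. With Lemma~\ref{lem:principal} this gives the bounds for $\|h_n\|$, and with Proposition~\ref{prop:nuttall} it gives (i).

The quotient $\Psi_n/\sigma$ is a meromorphic function on $\RS$ with divisor
\[
\mathcal D(\Psi_n)-\mathcal D_*-n\infty^{(1)}+(n+1)\infty^{(2)},
\]
so (iii) follows from Abel's theorem. Since $\Re\theta(\bm E,\cdot)=0$, formulas \eqref{ratio} and \eqref{szego} give, up to a unimodular constant,
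\[
\Psi_n^{(1)}/\Psi_n^{(2)}=\mathcal S^2e^{2\mathcal H_n}\exp\theta(\mathcal D_n'-\mathcal E_n,\cdot).
\]
The real part of the last exponent is $\OO(n^{-\delta})$ in a neighborhood of $K$. Hence the exponent itself is $\OO(n^{-\delta})$ on $K$, up to an imaginary constant. Multiplying by $\Psi_n^{(1)}\Psi_n^{(2)}=F_n/w$ and taking the square root, we obtain the formulas in (ii) for $\Psi_n^{(1)}$ and $\Psi_n^{(2)}$.

At the points considered in (ii), $|F_n|$ is bounded away from zero. By \eqref{Fnorm}, both $|\Psi_n^{(1)}|e^{-ng}$ and $|\Psi_n^{(2)}|e^{ng}$ are then comparable to $1$. So the errors in \eqref{additive} are relative errors $\OO(1/n)$, and (ii) follows.
\end{proof}

The last step of the proof also shows that, at the points considered in (ii),
\begin{equation}\label{twosided}
|Q_n|\asymp e^{ng},\qquad|R_n|\asymp e^{-ng}.
\end{equation}

\begin{remark}\label{rem:limits}
If the zeros of $w^2$ are simple, then $d$ is the genus of $\RS$. If moreover all $k_v$ are odd, then $\mathcal E_n$ is fixed and does not contribute to \eqref{defH}, and (iii) is the Jacobi inversion problem of \cite{MRS,AY15}. When $d$ exceeds the genus, (iii) imposes fewer conditions than there are points, and we do not determine the remaining parameters or $\mathcal E_n$. The cases worked out in \cite{BY20,BY23} indicate that they depend on transcendental local data. We have not optimized $\delta$; under their hypotheses, \cite{MRS,AY15} obtain $\OO(1/n)$. Also, $\mathfrak F$ does not contain all the Cauchy integrals considered in \cite{AY15,BY20,BY23}.
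\end{remark}

\section{Consequences, or two conjectures and the generalized Jacobi polynomials}\label{sec:consequences}

We begin with Stahl's conjecture. Recall that $\deg\Pi$ is the number of poles of $f$ in $D$.

\begin{theorem}\label{thm:spurious}
Let $f\in\mathfrak F$; in particular, $f$ may be any irrational algebraic function holomorphic at infinity. Let $K\subset\C\setminus\Gamma$ be closed. For all large $n$ the approximant $\pi_n$ has at most $d+\deg\Pi$ poles in $K$, and at most $d$ if $f$ has no poles in $K$. In the latter case, if $K$ is compact,
\[
|f-\pi_n|\asymp e^{-2ng}
\]
uniformly on the part of $K$ at distance at least $\varepsilon>0$ from $z_{1,n},\dots,z_{d,n}$.
\end{theorem}

\begin{proof}
If the bound on the number of poles fails for infinitely many $n$, we may assume that $h_n\to h\not\equiv0$ along these indices. Fix $v\in E$. By Theorem~\ref{thm:main}(i) and the maximum principle at the poles of $f$,
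\begin{equation}\label{hurwitz}
\frac{Q_n\cdot w\,\Pi R_n}{(z-v)^{d+\deg\Pi}}\longrightarrow\frac{\Pi h}{(z-v)^{d+\deg\Pi}}
\end{equation}
locally uniformly in $D$, infinity included. All these functions are holomorphic in $D$, and the left side vanishes at the zeros of $Q_n$. The limit has at most $d+\deg\Pi$ zeros, and at most $d$ of them lie away from the poles of $f$. Hurwitz's theorem gives a contradiction. The last assertion follows from \eqref{twosided}, since $f-\pi_n=R_n/Q_n$.
\end{proof}

Next comes the conjecture of Gonchar and the Chudnovskys. We write $\ord$ for the order of vanishing at infinity.

\begin{theorem}\label{thm:roth}
Let $f\in\mathfrak F$. All but finitely many reduced fractions $P/Q$ satisfy
\begin{equation}\label{roth}
\ord(f-P/Q)\le2\deg Q+d+1 .
\end{equation}
Equivalently, large consecutive normal indices differ by at most $d+1$. Consequently, every irrational algebraic Laurent series in $1/z$ over a field of characteristic zero has partial quotients of bounded degree.
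\end{theorem}

\begin{proof}
The left side of \eqref{hurwitz} vanishes at infinity to the order $\ord R_n-\deg Q_n-1$, and the right side to an order at most $d$. By Hurwitz's theorem, $\ord R_n\le\deg Q_n+d+1$ for all Pad\'e pairs of large index. If $P/Q$ violates \eqref{roth}, then $(P,Q)$ is a Pad\'e pair of index $n=\deg Q$ that violates this inequality. So $n$ is bounded, and $P/Q=\pi_n$ is one of finitely many fractions.

If $n<n'$ are consecutive normal indices, then $\ord(f-\pi_n)=n+n'$, and $n'-n$ is the degree of the corresponding partial quotient. This gives the equivalent form. Finally, the coefficients of an algebraic Laurent series in characteristic zero lie in a finitely generated field, which embeds in $\C$. The embedded series converges near infinity, and after its polynomial part is subtracted it belongs to $\mathfrak F$.
\end{proof}

\begin{remark}
The constant in \eqref{roth} is attained for every $d\ge1$, and $d$ cannot be replaced by the genus of $\RS$. Take $f=(1-z^{-k})^\alpha$ with $k\ge2$, $\alpha$ rational and $k\alpha\notin\Z$. Then $\Gamma=\{z:z^k\in[0,1]\}$, $T^2=z^{k-2}/(z^k-1)$ and $d=k-1$, while the genus is $\lfloor(k-1)/2\rfloor$. Since $f$ is a function of $z^k$, the degrees of its partial quotients are multiples of $k=d+1$.
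\end{remark}

We end with the functions \eqref{jacobi}, for which the error $\OO(1/n)$ can be retained in all configurations. Put $A=\prod(z-a_j)$ and $V=AT^2\in\P_{p-2}$, so that $(AV)^{1/2}=AT=Uw$. For $y_1=Q_nf$ and $y_2=R_n$ define $\mathsf h_n$ and $\mathsf D_n$ by
\begin{equation}\label{laguerre}
y_1'y_2-y_1y_2'=(2n+1)\frac{f\,\mathsf h_n}{A},\qquad
y_1'y_2''-y_1''y_2'=(2n+1)\,n(n+1)\frac{f\,\mathsf D_n}{A^2},
\end{equation}
where now $'=d/dz$. The left sides do not change if $y_2$ is replaced by $-P_n$, and at infinity they are $\OO(z^{-2})$ and $\OO(z^{-4})$. Hence $\mathsf h_n\in\P_{p-2}$ and $\mathsf D_n\in\P_{2p-4}$. Up to a common factor, these are the polynomials in the Laguerre equation of \cite[Theorem 3.1]{MRS}.

\begin{theorem}\label{thm:jacobi}
Let $f$ be given by \eqref{jacobi}, with arbitrary distinct $a_j\in\C$ and $\alpha_j\in\C\setminus\Z$. For all large $n$ and all normalized Pad\'e pairs,
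\[
C^{-1}\le\|\mathsf h_n\|\le C,\qquad\|\mathsf D_n-V\mathsf h_n\|\le C/n .
\]
Let $H_n=\sqrt{n(n+1)}\int\sqrt{\mathsf D_n/(A\mathsf h_n)}\,dz$, where the root is the one close to $T$. With a suitable constant of integration,
\[
Q_n=\frac{\mathsf h_n^{1/2}\,e^{H_n}}{f^{1/2}(AV)^{1/4}}\bigl(1+\OO(1/n)\bigr),\qquad
R_n=\frac{(f\mathsf h_n)^{1/2}\,e^{-H_n}}{(AV)^{1/4}}\bigl(1+\OO(1/n)\bigr),
\]
uniformly along paths of bounded length that lie in a fixed compact subset of $\C\setminus\Gamma$ and stay at distance at least $\varepsilon>0$ from the zeros of $\mathsf h_n$.
\end{theorem}

\begin{proof}
Consider the points of a compact subset of $\C\setminus\Gamma$ at distance at least $\varepsilon/2$ from the zeros of $Uh_n$. Write $y_1'/y_1=\varsigma+\omega$ and $y_2'/y_2=\varsigma-\omega$. By \eqref{twosided}, \eqref{normalization} and Cauchy's estimate, the functions $\varsigma$ and $\omega-nT$ and their derivatives are bounded at these points, while $T$ is bounded away from zero.

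The first identity in \eqref{laguerre} reads $2\omega AQ_nR_n=(2n+1)\mathsf h_n$. Hence
\begin{equation}\label{productjacobi}
\mathsf h_n=(AV)^{1/2}Q_nR_n\bigl(1+\OO(1/n)\bigr).
\end{equation}
By Theorem~\ref{thm:main}(i) it follows that $\|\mathsf h_n-Uh_n\|\to0$. This gives the bounds for $\|\mathsf h_n\|$. It also shows that, for large $n$, the paths in the statement consist of points of the kind considered here.

Dividing the second identity in \eqref{laguerre} by the first, we get
\[
n(n+1)\frac{\mathsf D_n}{A\mathsf h_n}=\omega^2-\varsigma^2+\varsigma'-\varsigma\,\frac{\omega'}{\omega}=\omega^2+\OO(1).
\]
Thus $\mathsf D_n/(A\mathsf h_n)=T^2+\OO(1/n)$, which gives the estimate for $\mathsf D_n-V\mathsf h_n$. Moreover, $\omega=H_n'+\OO(1/n)$. Integrating, we find $Q_nf/R_n=e^{2H_n}(1+\OO(1/n))$, and together with \eqref{productjacobi} this proves the asymptotic formulas.
\end{proof}

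Theorem 3.12 of \cite{MRS} is obtained there from these two formulas by expanding $H_n$ in abelian integrals, under the assumption that the zeros of $\mathsf h_n$ are bounded and separated. The formulas themselves thus need no such assumption, and \eqref{defH} is a form of the expansion that remains valid without it.

\end{document}
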